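\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\imag}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Scattering for the time-dependent BCS equation and\\ the dynamical phases of a superconductor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
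The time-dependent BCS equation describes the collisionless evolution of a homogeneous superconductor. It has been predicted since 2006 that the complex zeros of a conserved analytic function decide whether the order parameter dies out, settles to a constant modulus, or oscillates for ever. We prove this prediction for initial data of any size. If the function has $n$ zeros in the upper half-plane, all simple, and no singular inner factor, then the order parameter converges to that of a single solution of an $n$-spin system, and the pseudospins scatter in $L^1$. For H\"older data $n$ is the winding number of an explicit curve, whenever that curve avoids the origin. Under a Penrose-type stability condition we also obtain an $L^2$ estimate in time for the nonlinear equation. Finally, the results are applied to the standard interaction quench, where they establish the three dynamical phases and the exact thresholds between them.
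\end{abstract}

\tableofcontents

\section{Introduction}

The time-dependent BCS equation in pseudospin form,
\begin{equation}\label{eq:BCS}
\begin{aligned}
&\partial_t S(t,\e)=2\big(\e e_3-D(t)\big)\times S(t,\e),\\
&D(t)=g\int_\R S^\perp(t,\e)\,d\e,\qquad S(0,\e)=S_0(\e),
\end{aligned}
\end{equation}
see e.g.\ \cite{Anderson,VK,BLS,YAKE,YDGF}, is the Bogoliubov--de Gennes system for translation invariant states with a separable pairing interaction. Here $S(t,\e)\in\R^3$ is the pseudospin at energy $\e$, multiplied by the density of states. Its planar part is $S^\perp=(S_1,S_2,0)$, and $g>0$ is the coupling constant. The component $S_3$ encodes the occupation numbers and $S^\perp$ the pair amplitude. The main observable is the superconducting order parameter
\[
\Delta(t)=D_1(t)-iD_2(t).
\]

Each pseudospin keeps its length, so $\Delta$ can relax only through dephasing between different energies. Volkov and Kogan \cite{VK} found such a relaxation for the equation linearised around the ground state. Far from equilibrium there are three well-known regimes: $\Delta(t)$ tends to zero (phase I), $|\Delta(t)|$ tends to a positive constant (phase II), or $|\Delta(t)|$ keeps oscillating (phase III) \cite{BLS,YTA,BL,YD}. All three have been observed in a cavity simulator \cite{Young}.

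A criterion selecting the regime was proposed by Yuzbashyan, Tsyplyatyev and Altshuler \cite{YTA} and developed in \cite{YDGF}. Equation \eqref{eq:BCS} has a Lax representation \cite{YAKE}, and hence a conserved analytic function $\Lambda$. The prediction is that, if $\Lambda$ has $n$ pairs of non-real zeros, then $\Delta(t)$ approaches the order parameter of a system of only $n$ spins. The values $n=0,1,2$ give the three phases. This prediction rests on the exact solution for finitely many spins, on a physical argument that the continuous part of the spectrum dephases, and on numerical evidence. We are not aware of a proof for any of the three phases.

On the mathematical side, Frank, Hainzl, Schlein and Seiringer \cite{FHSS} treat translation invariant states close to equilibrium near the critical temperature. They show that the modulus of the Ginzburg--Landau order parameter stays almost constant, without identifying a limit. Much more is known about homogeneous Fermi gases without pairing, where small localised perturbations of Penrose-stable states disperse; see e.g.\ \cite{BHS,Smith,NY}. These results are perturbative, whereas the prediction of \cite{YTA} concerns arbitrary states.

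A related work is the treatment of the Alber equation by Athanassoulis, Athanassoulis, Ptashnyk and Sapsis \cite{AAPS}. There, linear Landau damping is reduced to a lower bound for a Cauchy integral on a half-plane. The bound is checked on a boundary curve by the argument principle, following Penrose \cite{Penrose}, and it yields an $L^2$ estimate for the mean field and a wave operator. Our stability condition, curve criterion and $L^2$ estimate are modelled on these statements, but concern the \emph{nonlinear} equation \eqref{eq:BCS}, with $\Lambda$ in the role of the dispersion function. We also go past the loss of stability, where the winding number of the curve counts the degrees of freedom that survive.

Several other ideas have predecessors in spectral theory. That limit points are reflectionless is the content of Remling's theorem for Jacobi matrices \cite{Remling}, and convergence to a single finite-gap orbit is analogous to Szeg\H{o}--Widom asymptotics \cite{Widom,CSZ}. Removing exponential growth with an Abelian integral is familiar from the $g$-function method \cite{DVZ}, and our $L^2$ estimate is a one-sided sum rule in the spirit of \cite{KS}. The spectral problem behind \eqref{eq:BCS} is not self-adjoint, so those results do not apply here. The main new steps are a bound on the propagator that is uniform in time (Lemma \ref{lm:apriori}) and the identification of its weak limits on the real axis (Lemma \ref{lm:boundary}).

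Section \ref{sec:prelim} fixes the notation and Section \ref{sec:main} states the results. Their proofs occupy Sections \ref{sec:strong}--\ref{sec:criterion}. Section \ref{sec:appl} works out the three phases and the interaction quench. Standard facts from complex analysis are collected in the Appendix.

\section{Mathematical preliminaries}\label{sec:prelim}

\subsection{Definitions and notations}

Throughout the paper
\[
S_0\in L^1(\R;\R^3)\cap L^p(\R;\R^3)\qquad\text{for some }1<p<\infty .
\]
We write $\C_+$ for the upper half-plane, $u$ for its points and $y=\imag u$. Boundary values on $\R$ are nontangential limits, denoted by $f(\e+i0)$. The Smirnov class $N^+$ and outer functions are recalled in Theorem \ref{th:smirnov}.

On $\C^3$ the products $\cdot$ and $\times$ are bilinear and $|\cdot|$ is the Hermitian norm. For matrices $\|\cdot\|$ is the operator norm. With the Pauli matrices $\sigma=(\sigma_1,\sigma_2,\sigma_3)$,
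\[
v\cdot\sigma=\begin{pmatrix}v_3&v_1-iv_2\\ v_1+iv_2&-v_3\end{pmatrix},\qquad
(v\cdot\sigma)^2=(v\cdot v)I,\qquad [v\cdot\sigma,v'\cdot\sigma]=2i(v\times v')\cdot\sigma .
\]
The Hilbert transform is $\mathbb H[f](\e)=\frac1\pi\,\mathrm{p.v.}\int f(x)(\e-x)^{-1}dx$.

Given a continuous planar field $D(t)$, let $R_D(t,\e)\in SO(3)$ be the propagator of $\dot v=2(\e e_3-D(t))\times v$, starting at time $0$. A \emph{solution} of \eqref{eq:BCS} is a function $S=R_DS_0$ for which $D=g\int S^\perp d\e$.

\subsection{Reformulation of the problem and heuristics}

The Lax vector of a solution is the Cauchy integral
\begin{equation}\label{eq:L}
L(t,u)=e_3+g\int_\R\frac{S(t,\e)}{\e-u}\,d\e,\qquad u\in\C_+ .
\end{equation}
The components of $L-e_3$ belong to the Hardy space $H^p$, and
\begin{equation}\label{eq:Lfacts}
|L-e_3|\leqslant \frac{g\|S_0\|_{L^1}}{y},\qquad
\lim_{y\to\infty}iy\,L^\perp(t,iy)=-D(t),\qquad
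L(t,\e+i0)=e_3-\pi g\big(\mathbb H[S]-iS\big).
\end{equation}
We have $|\partial_tS|/|\e-u|\leqslant C(u)|S_0|$, so we may differentiate under the integral. Writing $\e=u+(\e-u)$ gives
\begin{equation}\label{eq:Lax}
\partial_tL=2(ue_3-D)\times(L-e_3)+2e_3\times D=2(ue_3-D)\times L .
\end{equation}
Therefore
\[
\Lambda(u):=L(t,u)\cdot L(t,u)
\]
is independent of $t$. It belongs to $N^+$, and $\Lambda=1+O(1/y)$.

We will use the matrix form of \eqref{eq:Lax}. Set $A=L\cdot\sigma$ and define $U(t,u)\in SL_2(\C)$, entire in $u$, by
\begin{equation}\label{eq:U}
\partial_tU=-i(u\sigma_3-D\cdot\sigma)U,\qquad U(0,u)=I .
\end{equation}
Then $A^2=\Lambda I$ and $A(t,u)=U(t,u)A(0,u)U(t,u)^{-1}$. For real $\e$ we have $U\in SU(2)$, and conjugation by $U$ acts on vectors as $R_D$. Every nonzero vector solution $\psi$ of the differential equation in \eqref{eq:U} satisfies
\begin{equation}\label{eq:growth}
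\partial_t\log|\psi|=y\,\frac{|\psi_1|^2-|\psi_2|^2}{|\psi|^2},\qquad\text{so that}\qquad\|U(t,u)\|\leqslant e^{|t|y}\quad (y\geqslant0).
\end{equation}

To see the meaning of $\Lambda$, put $S^-=S_1-iS_2$, so that $\partial_tS^-=-2i\e S^--2i\Delta S_3$. Linearising around a normal state $S=S_3(\e)e_3$, one finds a growing mode $e^{-2iut}$ exactly when $L_3(u)=0$. For such a state $\Lambda=L_3^2$. Thus $\Lambda$ is a conserved nonlinear version of the squared dispersion function, which suggests the following definition.

\begin{definition}[Stability condition and finite type]\label{def:type}
The datum $S_0$ is \emph{stable} if $\inf_{\C_+}|\Lambda|\geqslant\kappa$ for some $\kappa>0$. It is of \emph{finite type} if $\Lambda$ has finitely many zeros $u_1,\dots,u_n$ in $\C_+$, listed with multiplicity, and
\[
O:=\Lambda/\cB\ \text{ is outer},\qquad\text{where}\qquad \cB(u)=\prod_{j=1}^n\frac{u-u_j}{u-\overline{u_j}} .
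\]
In that case we put $Z=\{u_1,\dots,u_n\}$ and
\[
Q(u)=\prod_{j=1}^n(u-u_j)(u-\overline{u_j}),\qquad
\varphi(u)=\frac{\sqrt{O(u)}}{\prod_{j=1}^n(u-\overline{u_j})},\qquad
\varrho(\e)=\frac{\imag\varphi(\e+i0)}{\pi g},
\]
where $\sqrt O\to1$ as $y\to\infty$. Note that $\Lambda=\varphi^2Q$.
\end{definition}

A stable datum is of finite type with $n=0$, since then both $\Lambda$ and $1/\Lambda$ lie in $N^+$.

\begin{definition}[$n$-spin solutions]\label{def:nspin}
Let $\cT_Q$ be the set of polynomials $P(u)=u^ne_3+u^{n-1}P_{n-1}+\dots+P_0$ with $P_j\in\R^3$ and $P\cdot P=Q$. Put $D_P=-P_{n-1}^\perp$, or $D_P=0$ if $n=0$. An \emph{$n$-spin solution} is a curve $P(t)\in\cT_Q$ satisfying
\begin{equation}\label{eq:nspin}
\partial_tP=2(ue_3-D_P)\times P .
\end{equation}
Its order parameter is $\Delta_P=(D_P)_1-i(D_P)_2$, and we write $R_P$ for $R_{D_P}$.
\end{definition}

The set $\cT_Q$ is compact, because $|P|^2=Q$ on $\R$. Equation \eqref{eq:nspin} is the finite-dimensional reduced system of \cite{YTA,YDGF}, written in Lax form.

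\section{Main results}\label{sec:main}

We begin with the elementary existence theory.

\begin{theorem}[Global well-posedness]\label{th:wp}
Equation \eqref{eq:BCS} has a unique solution for $t\in\R$. It satisfies $|S(t,\e)|=|S_0(\e)|$ and $|\Delta(t)|\leqslant g\|S_0\|_{L^1}$.
\end{theorem}

The proof is in Section \ref{sec:strong}.

\begin{theorem}[Limit states]\label{th:limit}
Let $S_0$ be of finite type. For every sequence $t_k\to+\infty$ there are a subsequence and an $n$-spin solution $P$ such that
\[
\Delta(t_k+t)\to\Delta_P(t)\ \text{ locally uniformly in }t,\qquad
S(t_k+t,\cdot)\rightharpoonup\varrho\,P(t,\cdot)\ \text{ weakly in }L^1\text{ for each }t .
\]
\end{theorem}

When the zeros are simple no subsequence is needed, and the whole solution can be described in a strong norm.

\begin{theorem}[Nonlinear scattering]\label{th:scat}
Let $S_0$ be of finite type, with $u_1,\dots,u_n$ distinct. Then there are an $n$-spin solution $P$ and a profile $S_+$ with $|S_+|=|S_0|$ such that
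\begin{equation}\label{eq:scat}
\lim_{t\to+\infty}\Big(|\Delta(t)-\Delta_P(t)|+\|S(t,\cdot)-R_P(t,\cdot)S_+\|_{L^1(\R)}\Big)=0 .
\end{equation}
The component of $S_+$ along $P$ is given by
\begin{equation}\label{eq:occupation}
S_+(\e)\cdot P(0,\e)=Q(\e)\varrho(\e)\qquad\text{for a.e. }\e .
\end{equation}
\end{theorem}

Both theorems are proved in Section \ref{sec:proof}. Formula \eqref{eq:occupation} determines the final quasiparticle distribution from the initial data, as predicted in \cite{YDGF}.

\begin{corollary}[The three dynamical phases]\label{cor:phases}
Under the assumptions of Theorem \ref{th:scat} write $u_j=x_j+iy_j$. As $t\to+\infty$:
\begin{enumerate}
\item[(I).] If $n=0$, then $\Delta(t)\to0$.
\item[(II).] If $n=1$, then $\Delta(t)=y_1e^{-2ix_1t+i\vartheta}+o(1)$ for some $\vartheta\in\R$.
\item[(III).] If $n=2$, then $|\Delta(t)|^2=\rho(t)+o(1)$, where $\rho$ is a non-constant periodic solution of
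\begin{equation}\label{eq:cubic}
\dot\rho^2=4\big((y_1+y_2)^2-\rho\big)\big(\rho-(y_1-y_2)^2\big)\big(\rho+(x_1-x_2)^2\big).
\end{equation}
Moreover $\liminf|\Delta|=|y_1-y_2|$ and $\limsup|\Delta|=y_1+y_2$.
\end{enumerate}
\end{corollary}

This is derived in Section \ref{sec:phases}.

\begin{theorem}[Landau damping for large stable data]\label{th:L2}
If $S_0\in L^1\cap L^2$ is stable with constant $\kappa$, then
\[
\|\Delta\|_{L^2(0,\infty)}\leqslant C(\kappa)\,g\,\|S_0\|_{L^2(\R)} .
\]
\end{theorem}

The proof is in Section \ref{sec:L2}.

\begin{theorem}[Checking the finite type condition]\label{th:crit}
Each of the following implies that $S_0$ is of finite type.
\begin{enumerate}
\item[(A).] There are $c,\delta>0$, an integer $M\geqslant0$ and finitely many $a_j\in\R$ such that
\[
|\Lambda(u)|\geqslant c\prod_j\min\{1,|u-a_j|\}^M\qquad\text{for }0<y<\delta .
\]
\item[(B).] $S_0$ is uniformly H\"older continuous, and the closed curve
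\[
\Gamma=\Big\{\big(e_3-\pi g(\mathbb H[S_0]-iS_0)\big)^2(\e),\ \e\in\R\Big\}\cup\{1\},\qquad v^2:=v\cdot v,
\]
does not pass through $0$.
\item[(C).] $S_0$ is uniformly H\"older continuous and real-analytic.
\end{enumerate}
In case (B), $n$ is the winding number of $\Gamma$ around $0$, and $S_0$ is stable exactly when this number is zero.
\end{theorem}

The proof is in Section \ref{sec:criterion}. Section \ref{sec:quench} applies (A) to the interaction quench, for all values of the parameters.

\begin{remark}[Scope of the results]
There is no smallness assumption, and Theorems \ref{th:limit} and \ref{th:scat} require no smoothness. Sharp band edges and van Hove singularities in $L^p$ are allowed. We do not prove a rate in \eqref{eq:scat}, so the $t^{-1/2}$ law of \cite{VK,YTA} is not addressed. Data that are not of finite type, and non-integrable densities of states, are not covered either.
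\end{remark}

\section{Strong solutions for the BCS equation}\label{sec:strong}

\subsection{Proof of Theorem \ref{th:wp}}

By Duhamel's formula,
\begin{equation}\label{eq:Rlip}
\|R_D(t,\e)-R_{\widetilde D}(t,\e)\|\leqslant2\Big|\int_0^t|D-\widetilde D|\,ds\Big|\qquad\text{for all }\e\in\R .
\end{equation}
Hence Picard iteration for $D=g\int(R_DS_0)^\perp d\e$ converges on every bounded time interval, and the fixed point is unique. The bounds hold because $R_D$ is a rotation. \qed

\subsection{Weak limits and reflectionless states}

Let $\cX=\{X:\R\to\R^3\text{ measurable},\ |X|\leqslant|S_0|\text{ a.e.}\}$. This set is weakly sequentially compact in $L^p$, and on it weak convergence in $L^p$ and in $L^1$ coincide. For $X\in\cX$ we denote by $X(t)$ the solution with datum $X$, and by $\Delta_X,L_X,A_X,U_X$ the associated quantities. For the given datum $S_0$ we use the subscript $S$. Let $\cX_\Lambda$ consist of those $X\in\cX$ with $L_X\cdot L_X=\Lambda$.

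\begin{lemma}[Weak continuity]\label{lm:weak}
Suppose $X_k\rightharpoonup X$ in $\cX$. Then $\Delta_{X_k}\to\Delta_X$ locally uniformly. For each $t$, $X_k(t)\rightharpoonup X(t)$ and $L_{X_k}(t,\cdot)\to L_X(t,\cdot)$ locally uniformly on $\C_+$. In particular $\cX_\Lambda$ is weakly closed and invariant under the flow.
\end{lemma}

\noindent{\bf Proof:} The fields $D_k$ are uniformly bounded. They are equicontinuous because
\[
|D_k(t)-D_k(s)|\leqslant 2g\int_\R\min\big\{1,(|\e|+g\|S_0\|_{L^1})|t-s|\big\}|S_0|\,d\e .
\]
If a subsequence converges locally uniformly to $D$, then \eqref{eq:Rlip} gives $R_{D_k}X_k\rightharpoonup R_DX$. So $R_DX$ is a solution, and it equals $X(t)$ by uniqueness. The convergence of the Lax vectors follows from \eqref{eq:L} and \eqref{eq:Lfacts}. \qed

\medskip
From here to the end of Section \ref{sec:proof}, $S_0$ is of finite type. We call $X\in\cX_\Lambda$ \emph{reflectionless} if
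\[
L_X(0,\e+i0)\big/\sqrt{\Lambda(\e+i0)}\in\R^3\qquad\text{for a.e. }\e .
\]
The choice of square root does not matter. Let $\cF$ be the set of reflectionless states.

\begin{lemma}[Structure of $\cF$]\label{lm:refl}
A state $X\in\cX_\Lambda$ belongs to $\cF$ if and only if $L_X(0,\cdot)=\varphi P$ for some $P\in\cT_Q$. The set $\cF$ is weakly closed and invariant. For $X\in\cF$ there is an $n$-spin solution $P$ with $\Delta_X=\Delta_P$, $L_X(t,\cdot)=\varphi P(t,\cdot)$ and $X(t)=\varrho P(t,\cdot)$.
\end{lemma}

\noindent{\bf Proof:} Let $X\in\cF$ and $L=L_X(0,\cdot)$. On $\R$ the vector $L/\sqrt\Lambda$ is real with square $1$, so $|L|^2=|\Lambda|=|O|$. Since $\sqrt O$ is outer, $L/\sqrt O$ lies in $N^+$. Its boundary values have norm one, so it is bounded. Thus $P:=L/\varphi$ is holomorphic in $\C_+$ with $|P(u)|\leqslant C(1+|u|)^n$. Its boundary values $\pm\sqrt Q\,L/\sqrt\Lambda$ are real. By reflection (Lemma \ref{lm:bv}) and Liouville's theorem, $P$ is a real polynomial of degree at most $n$. Since $u^n\varphi\to1$ and $L\to e_3$ as $y\to\infty$, and $P\cdot P=\Lambda/\varphi^2=Q$, we have $P\in\cT_Q$. The converse is immediate from $\Lambda=\varphi^2Q$, as $Q>0$ on $\R$.

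This description and the compactness of $\cT_Q$ show that $\cF$ is closed. It is invariant because $L_X(t,\e+i0)$ is obtained from $L_X(0,\e+i0)$ by a real rotation. Hence $L_X(t,\cdot)=\varphi P(t,\cdot)$ with $P(t)\in\cT_Q$. The last two identities in \eqref{eq:Lfacts} give $D=D_P$ and $X(t)=\varrho P(t,\cdot)$, and \eqref{eq:Lax} becomes \eqref{eq:nspin}. \qed

\section{The normalised propagator}\label{sec:Y}

In this section we show that the growth of $U_X(t,u)$ is determined by $Q$, up to a factor that is bounded uniformly in time.

Let $\cR$ be the compact Riemann surface obtained by normalising the curve $w^2=Q(u)$. It is a pair of spheres if $Q$ is a square. It has two points $\infty_\pm$ over $u=\infty$, at which $w/u^n\to\pm1$.

\begin{lemma}[The growth rate]\label{lm:h}
There is a real harmonic function $h$ on $\cR\setminus\{\infty_\pm\}$ such that $h(u,-w)=-h(u,w)$, $h=0$ over the real axis, and $h\mp\imag u$ extends harmonically to $\infty_\pm$ with value $0$.
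\end{lemma}

\noindent{\bf Proof:} By Theorem \ref{th:potential}(ii) there is a harmonic function $h_0$ with singular parts $\pm\imag u$ at $\infty_\pm$. The conjugation $(u,w)\mapsto(\overline u,\overline w)$ fixes $\infty_\pm$. It also fixes the points over $\R$, since $Q>0$ there. So $h(u,w)=\frac12\big(h_0(u,w)-h_0(\overline u,\overline w)\big)$ has the last two properties. The function $h(u,w)+h(u,-w)$ is harmonic on all of $\cR$ and vanishes at $\infty_\pm$. Hence it is zero. \qed

\medskip
For $u\in\C_+\setminus Z$, the two eigenvalues of $A_X(t,u)$ are the two roots $\ell=\varphi(u)w$ of $\ell^2=\Lambda(u)$. We write $h(u,\ell)$ for $h(u,w)$, and
\[
\Pi_\ell=\tfrac12\big(I+A_X(0,u)/\ell\big)
\]
for the spectral projections. For large $y$ the roots are $\ell=\pm1+O(1/y)$, and then $h(u,\ell)=\pm y+O(1/y)$.

For $X\in\cX_\Lambda$ let $M_X$ be an outer function with modulus $\max\{1,\|A_X(0,\e+i0)\|\}$ on $\R$, and set $m_X=|M_X|\,|\Lambda|^{-1/2}$. Theorem \ref{th:smirnov} gives $|\ell|\leqslant\|A_X(0,u)\|\leqslant|M_X(u)|$. Since $\log|M_X|\in L^p(\R)$, H\"older's inequality in the Poisson integral gives
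\begin{equation}\label{eq:m}
1\leqslant m_X(u)\leqslant1+Cy^{-1/p}\qquad\text{for large }y .
\end{equation}

\begin{lemma}[Uniform-in-time bound]\label{lm:apriori}
For $X\in\cX_\Lambda$, $t\in\R$, $u\in\C_+\setminus Z$ and either root $\ell$,
\[
\|U_X(t,u)\Pi_\ell\|\leqslant m_X(u)\,e^{t\,h(u,\ell)} .
\]
\end{lemma}

\noindent{\bf Proof:} Fix $t$ and consider
\[
v(u)=\max_{\ell^2=\Lambda(u)}\Big\{\log\big\|U_X(t,u)\big(\ell I+A_X(0,u)\big)\big\|-t\,h(u,\ell)\Big\}-\log|2M_X(u)| .
\]
Locally on $\C_+\setminus Z$ this is the maximum of two subharmonic functions, so it is subharmonic. By \eqref{eq:growth}, $v\leqslant|t|(y+|h|)$. Thus $v$ is bounded above on every horizontal strip, and $\limsup v\leqslant0$ at every real point.

Now let $y$ be large and $\ell=\pm1+O(1/y)$. The matrix $\ell I+A_X(0,u)$ has rank one. If $\psi$ spans its range, then $U_X(s,u)\psi$ is an eigenvector with eigenvalue $\ell$ of $A_X(s,u)=\sigma_3+O(1/y)$. It therefore makes an angle $O(1/y)$ with the first coordinate axis for the sign $+$, and with the second for the sign $-$, uniformly in $s$. By \eqref{eq:growth},
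\[
\log\big(|U_X(t,u)\psi|/|\psi|\big)=\pm ty+O(|t|/y)=t\,h(u,\ell)+O(|t|/y).
\]
Hence $v$ is bounded above on all of $\C_+\setminus Z$. Theorem \ref{th:potential}(i) gives $v\leqslant0$, which is the claim. \qed

\medskip
A \emph{local phase} is a holomorphic function $\theta$ on an open subset of $\C_+$ such that $\real(\theta\ell)=h(u,\ell)$ for both roots $\ell$, off $Z$. Since $h$ is odd in $\ell$, one obtains a local phase on any simply connected subset of $\C_+\setminus Z$ by choosing a branch $\ell$ and a holomorphic $\Theta$ with $\real\Theta=h$, and putting $\theta=\Theta/\ell$. We record four facts.

\begin{enumerate}
\item[(P1)] Locally off $Z$, two local phases differ by $i\varpi/\ell$ for a real constant $\varpi$.
\item[(P2)] On a strip $0<y<y_0$ below $Z$ we fix a local phase $\theta_0$. The function $\Theta=\theta_0\ell$ extends holomorphically across $\R$, where it equals $i\tau(\e)$ with $\tau$ real. The zeros of $\tau'$ are isolated, since otherwise $h$ would vanish on a component of $\cR$.
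\item[(P3)] For large $y$ there is a local phase $\theta_\infty$ with $\theta_\infty\ell=-iu+O(1/y)$ for the root $\ell$ near $1$.
\item[(P4)] There is a local phase on a full disc around each \emph{simple} zero $u_j$. Indeed, in the local parameter $\sqrt{u-u_j}$ the function $h$ is odd, so $\Theta$ can be chosen odd. As $\ell$ is odd with a simple zero, $\Theta/\ell$ is holomorphic in $u$.
\end{enumerate}

Given a local phase, we define the normalised propagator
\[
Y_X(t,u)=U_X(t,u)\exp\big(-t\theta(u)A_X(0,u)\big),\qquad\text{so that off }Z\qquad Y_X=\sum_\ell e^{-t\theta\ell}\,U_X\Pi_\ell .
\]
It is holomorphic in $u$, and by Lemma \ref{lm:apriori}
\begin{equation}\label{eq:Y}
\det Y_X=1,\qquad A_X(t)Y_X(t)=Y_X(t)A_X(0),\qquad \|Y_X\Pi_\ell\|\leqslant m_X,\qquad\|Y_X^{\pm1}\|\leqslant2m_X .
\end{equation}
So $\{Y_X(t,\cdot)\}_{t\in\R}$ is a normal family. Near a simple zero this follows from the maximum principle on a small circle.

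\begin{lemma}[Normalisation at infinity]\label{lm:infty}
For the local phase $\theta_\infty$ and large $y$,
\[
\sup_{t\in\R}\|Y_X(t,iy)-I\|\leqslant Cy^{-1/p} .
\]
\end{lemma}

\noindent{\bf Proof:} Write $Y=Y_X(t,u)$. The constants below do not depend on $t$. Both $A_X(t)$ and $A_X(0)$ equal $\sigma_3+O(1/y)$, so \eqref{eq:Y} shows that $Y_{12}$ and $Y_{21}$ are $O(1/y)$. The projections $\Pi_\ell$ are within $O(1/y)$ of the coordinate projections. Hence \eqref{eq:m} and \eqref{eq:Y} give $|Y_{11}|,|Y_{22}|\leqslant1+Cy^{-1/p}$, while $Y_{11}Y_{22}=1+O(y^{-2})$. It follows that $\big|\log|Y_{11}|\big|\leqslant Cy^{-1/p}$ on a half-plane. The interior gradient estimate for harmonic functions then gives
\begin{equation}\label{eq:grad}
|\partial_u\log Y_{11}|\leqslant Cy^{-1-1/p} .
\end{equation}
Let $\ell$ be the root near $1$ and $\psi(s)$ the first column of $U_X(s,u)\Pi_\ell$. Then $\dot\psi_1=-iu\psi_1+i\Delta_X\psi_2$, with $\psi_2/\psi_1=O(1/y)$ and $\psi_1(0)=1+O(1/y)$. Together with (P3), this shows that $Y_{11}(t,iy)\to1$ as $y\to\infty$ for each fixed $t$. Integrating \eqref{eq:grad} from $i\infty$ gives $Y_{11}(t,iy)=1+O(y^{-1/p})$ uniformly in $t$. The same bound for $Y_{22}$ follows from their product. \qed

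\section{Proof of Theorems \ref{th:limit}, \ref{th:scat} and \ref{th:L2}}\label{sec:proof}

\subsection{The picture on the real axis}

We use the local phase $\theta_0$ of (P2). Replacing $\ell$ by $-\ell$ changes the sign of $\tau$. On each interval between zeros of $\tau'$ we choose the root for which $\tau'>0$. For this root $h(\e+iy,\ell)=-\tau'(\e)y+O(y^2)$ is negative just above the interval.

Fix $X\in\cX_\Lambda$. For a.e.\ $\e$ let $N=A_X(0,\e+i0)/\ell(\e+i0)$ and $\Pi=\frac12(I+N)$. Let $E$ be the \emph{orthogonal} projection onto the range of $\Pi$, and put
\[
J=2E-I,\qquad K=\Pi-E,\qquad T=I+K .
\]
These matrices depend on $X$ and $\e$, but not on time. From $E\Pi=\Pi$ and $\Pi E=E$ we get
\begin{equation}\label{eq:algebra}
K^2=0,\qquad JK=\Pi K=K=-KJ,\qquad N=J+2K,\qquad TNT^{-1}=J .
\end{equation}
If $X\in\cF$, then $N$ is Hermitian and $K=0$. Finally, let
\[
V_X(t,\e)=U_X(t,\e)\,e^{-it\tau(\e)J}\in SU(2).
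\]

\begin{lemma}[Boundary values of the limits]\label{lm:boundary}
Suppose that $Y_X(t_k,\cdot)\to Y_*$ locally uniformly on the strip $0<y<y_0$. Assume that $t_k\to+\infty$, or that $X\in\cF$ and the $t_k$ are arbitrary. Then
\[
Y_*(\e+i0)=V_*(\e)\,T(\e),\qquad V_*(\e)\in SU(2)\qquad\text{for a.e. }\e ,
\]
and $V_X(t_k,\cdot)\to V_*$ locally in measure.
\end{lemma}

\noindent{\bf Proof:} For real $a$, \eqref{eq:algebra} gives
\[
e^{-iaN}=e^{-ia}\Pi+e^{ia}(I-\Pi)=e^{-iaJ}\big(T-e^{2ia}K\big).
\]
So the boundary values of $Y_X(t)$ are $V_X(t)(T-e^{2it\tau}K)$. In particular $Y_X(t)\Pi K=V_X(t)K$, and therefore
\begin{equation}\label{eq:split}
Y_X(t)=V_X(t)\,T-\big(e^{2it\tau}\,Y_X(t)\Pi\big)K\qquad\text{a.e. on }\R .
\end{equation}

Work on a compact interval where $\tau'>0$, and on a rectangle above it where $h<0$. The function $q=\ell/M_X$ is holomorphic there with $|q|=1/m_X\leqslant1$, and its boundary values are nonzero a.e. By \eqref{eq:Y},
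\[
\|qY_X(t_k)\|\leqslant2,\qquad\big\|q\,e^{2t_k\Theta}\,Y_X(t_k)\Pi_\ell\big\|\leqslant e^{2t_kh}.
\]
By Lemma \ref{lm:bv}, the boundary values of $qY_X(t_k)$ converge weak-$*$ to those of $qY_*$. If $t_k\to+\infty$, the boundary values of the second function converge weak-$*$ to zero. If $X\in\cF$, the last term of \eqref{eq:split} is absent.

Now test \eqref{eq:split} against bounded functions supported on sets where $K$ and $1/q$ are bounded. Such sets exhaust the interval up to a null set. We find that $V_X(t_k)$ converges weak-$*$ to $V_*:=Y_*T^{-1}$.

The real span of $SU(2)$ consists of the matrices $a_0I+ia\cdot\sigma$ with $(a_0,a)\in\R^4$, and such a matrix has determinant $a_0^2+|a|^2$. The weak limit $V_*$ takes its values in this span, and $\det V_*=\det Y_*=1$. Hence $V_*\in SU(2)$ a.e. The Hilbert--Schmidt norm is thus preserved in the limit, so the convergence is strong in $L^2$ of the interval. \qed

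\subsection{Identification of the limit states}

\noindent{\bf Proof of Theorem \ref{th:limit}:} Pass to a subsequence along which $S(t_k)\rightharpoonup X\in\cX_\Lambda$ and $Y_S(t_k,\cdot)\to Y_*$ on the strip. By \eqref{eq:Y} and Lemma \ref{lm:weak}, $A_X(0)=Y_*A_S(0)Y_*^{-1}$ there. Taking boundary values and using Lemma \ref{lm:boundary} and \eqref{eq:algebra}, we obtain
\[
A_X(0,\e+i0)/\ell=V_*\,TNT^{-1}\,V_*^{-1}=V_*JV_*^{-1}.
\]
This matrix is Hermitian, so $X\in\cF$. Lemmata \ref{lm:weak} and \ref{lm:refl} complete the proof. \qed

\subsection{Construction of the wave operator}

\noindent{\bf Proof of Theorem \ref{th:scat}:} The zeros are now simple. By (P4), $\C_+$ is covered by the domains of countably many local phases, among which we include $\theta_0$ and $\theta_\infty$. Subsequences will be chosen, by a diagonal argument, so that the normalised propagators converge for all these phases. Below, $N,J,K,T$ refer to the datum $S_0$.

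\medskip\noindent{\bf Step 1: the comparison solution.} Choose $t_k\to+\infty$ such that
\[
S(t_k)\rightharpoonup X',\qquad X'(-t_k)\rightharpoonup X,\qquad Y_S(t_k)\to Y^{(1)},\qquad Y_{X'}(-t_k)\to Y^{(2)} .
\]
The preceding proof shows that $X'\in\cF$, and then $X\in\cF$ by Lemma \ref{lm:refl}. Let $P$ be the $n$-spin solution associated with $X$. Define
\[
\cG=Y^{(2)}Y^{(1)} .
\]

We claim that $\cG$ does not depend on the local phase. Replace $\theta$ by $\theta+i\varpi/\ell$, as in (P1). By \eqref{eq:Y}, the product $Y_{X'}(-t_k)Y_S(t_k)$ becomes
\[
Y_{X'}(-t_k)\Big[e^{it_k\varpi A_{X'}(0)/\ell}\,e^{-it_k\varpi A_S(t_k)/\ell}\Big]Y_S(t_k).
\]
The bracket tends to $I$, because $A_S(t_k)\to A_{X'}(0)$ and $e^{iaA/\ell}=I\cos a+i(A/\ell)\sin a$. This proves the claim. Thus $\cG:\C_+\to SL_2(\C)$ is single-valued and holomorphic, and \eqref{eq:Y} gives
\begin{equation}\label{eq:inter}
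\cG\,A_S(0)=A_X(0)\,\cG .
\end{equation}
Lemma \ref{lm:boundary}, applied to both factors, shows that
\begin{equation}\label{eq:W}
\cG(\e+i0)=\cW(\e)T(\e),\qquad\cW(\e)\in SU(2)\quad\text{a.e.}
\end{equation}

\medskip\noindent{\bf Step 2: rigidity.} Consider the holomorphic function on $\C_+$
\[
G_t=U_S(t)\,\cG^{-1}\,U_X(t)^{-1}=Y_S(t)\,\cG^{-1}\,Y_X(t)^{-1}.
\]
The second equality holds for any local phase, by \eqref{eq:inter}. We show that $G_t\to I$ locally uniformly as $t\to+\infty$.

Any sequence of times tending to $+\infty$ has a subsequence $s_k$ along which $Y_S(s_k)\to Y^{(3)}$ and $Y_X(s_k)\to Y^{(4)}$. Then $G_{s_k}\to G:=Y^{(3)}\cG^{-1}(Y^{(4)})^{-1}$. By \eqref{eq:Y},
\[
\|\cB^2G\|\leqslant16\,\big|M_S^2M_{X'}M_X/O^2\big| .
\]
The right side is the modulus of an outer function, and $G$ is holomorphic at the points of $Z$. Hence $G\in N^+$.

By Lemma \ref{lm:boundary}, on $\R$ we have $Y^{(3)}=V^{(3)}T$ with $V^{(3)}\in SU(2)$, and $Y^{(4)}\in SU(2)$. So, by \eqref{eq:W},
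\begin{equation}\label{eq:Gbdry}
G(\e+i0)=V^{(3)}\cW^{-1}(Y^{(4)})^{-1}\in SU(2)\quad\text{a.e.}
\end{equation}
It follows that $G$ is bounded on $\C_+$. Writing $G=a_0I+ia\cdot\sigma$, the four coefficients are bounded holomorphic functions with real boundary values. They are constant, by reflection and Liouville's theorem. Lemma \ref{lm:infty}, applied to all four $Y^{(j)}$, gives $G(iy)\to I$ as $y\to\infty$. Hence $G=I$.

\medskip\noindent{\bf Step 3: the order parameter.} By \eqref{eq:inter}, $A_S(t)G_t=G_tA_X(t)$. So $L_S(t)-L_X(t)\to0$ locally uniformly on $\C_+$. A real integrable function is determined by its Cauchy integral on $\C_+$. By weak compactness, therefore, $S(t)-X(t)\rightharpoonup0$ in $L^1$. Integrating in $\e$ gives $\Delta(t)-\Delta_P(t)\to0$.

\medskip\noindent{\bf Step 4: the pseudospins.} On $\R$, equations \eqref{eq:algebra}, \eqref{eq:inter} and \eqref{eq:W} give
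\begin{equation}\label{eq:NX}
A_X(0,\e+i0)/\ell=\cW J\cW^{-1}.
\end{equation}
Consequently
\[
V_S(t)-Y_X(t)\cW=\big(U_S(t)-U_X(t)\cW\big)e^{-it\tau J}\qquad\text{a.e. on }\R .
\]
Along $s_k$ the left side converges locally in measure to $V^{(3)}-Y^{(4)}\cW$, by Lemma \ref{lm:boundary}. This limit is zero, by \eqref{eq:Gbdry} and $G=I$. The matrix $\cW$ does not depend on the sequence $s_k$. Hence $U_S(t)-U_X(t)\cW\to0$ locally in measure as $t\to+\infty$. Define $S_+$ by
\[
S_+\cdot\sigma=\cW\,(S_0\cdot\sigma)\,\cW^{-1}.
\]
Then $|S_+|=|S_0|$, and $S(t)-R_P(t)S_+$ tends to zero locally in measure. It is dominated by $2|S_0|$, so it tends to zero in $L^1$. This proves \eqref{eq:scat}.

Finally, write $J=\mathbf n\cdot\sigma$ with $\mathbf n\in\R^3$. By \eqref{eq:algebra},
\[
L_S(0,\e+i0)\cdot\mathbf n=\tfrac12\ell\operatorname{tr}(NJ)=\ell .
\]
Taking imaginary parts and using \eqref{eq:Lfacts} gives $\pi g\,S_0\cdot\mathbf n=\imag\ell$. Here $\ell=\varphi w$ with $w=\pm\sqrt Q$ real. By \eqref{eq:NX}, the rotation induced by $\cW$ takes $\mathbf n$ to $P(0,\e)/w$. So $S_+\cdot P(0,\e)=w\imag\ell/(\pi g)=Q\varrho$. \qed

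\subsection{The $L^2$ estimate for the order parameter}\label{sec:L2}

\noindent{\bf Proof of Theorem \ref{th:L2}:} Here $n=0$. Let $\ell=\sqrt\Lambda$ be the root tending to $1$ as $y\to\infty$, so that $h(u,\pm\ell)=\pm y$. Put $\xi=L(0,\cdot)/\ell-e_3$, and let
\[
\psi=\tfrac12\big(-(\xi_1-i\xi_2),\ 2+\xi_3\big)^T
\]
be the second column of $\Pi_{-\ell}$. From $(e_3+\xi)\cdot(e_3+\xi)=1$ we get $\xi_3=-\frac12\xi\cdot\xi$, and therefore
\begin{equation}\label{eq:psi}
\big||\psi|^2-1\big|\leqslant|\xi|^2 .
\end{equation}

Fix $t>0$. By Lemma \ref{lm:apriori}, $F(t,u)=e^{-iut}U(t,u)\psi(u)$ belongs to $N^+$. On $\R$ we have $|F|=|\psi|$. The Poisson kernel at $iy$ is at most $1/(\pi y)$, so Theorem \ref{th:smirnov}, \eqref{eq:growth} and \eqref{eq:psi} give
\[
\int_0^t\frac{2y\,|F_1(s,iy)|^2}{|F(s,iy)|^2}\,ds=\log\frac{|F(t,iy)|}{|\psi(iy)|}\leqslant\frac{\|\xi\|_{L^2(\R)}^2}{2\pi y}+O(y^{-2}).
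\]
Since $F(s,iy)$ is an eigenvector of $A(s,iy)$ with eigenvalue $-\ell$, we have $F_1/F_2=-(L_1-iL_2)/(\ell+L_3)$. By \eqref{eq:Lfacts}, $y|F_1/F_2|\to|\Delta(s)|/2$ as $y\to\infty$. Multiplying by $y$ and using Fatou's lemma, we obtain
\[
\int_0^t|\Delta(s)|^2ds\leqslant\frac1\pi\|\xi\|^2_{L^2(\R)} .
\]

It remains to bound $\xi$. On $\R$ the stability condition gives $\big|\log|\Lambda|\big|\leqslant C(\kappa)|L-e_3|$, and $\|L-e_3\|_{L^2}=\sqrt2\,\pi g\|S_0\|_{L^2}$. Since $\Lambda$ is outer, the branch of $\log\Lambda$ vanishing at $i\infty$ lies in $H^2$, with norm $\sqrt2\,\|\log|\Lambda|\|_{L^2}$. Also $|1/\ell-1|\leqslant\frac12\kappa^{-1/2}|\log\Lambda|$. Writing $\xi=(L-e_3)/\ell+(1/\ell-1)e_3$, we conclude that $\|\xi\|_{L^2}\leqslant C(\kappa)g\|S_0\|_{L^2}$. \qed

\section{Proof of Theorem \ref{th:crit}}\label{sec:criterion}

\noindent{\bf Condition (A).} By dominated convergence, $\Lambda\to1$ as $|u|\to\infty$ in $y\geqslant\delta$. There are no zeros in $0<y<\delta$, so $\Lambda$ has finitely many zeros. The function $O=\Lambda/\cB$ belongs to $N^+$, and
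\[
\frac1{O(u)}\prod_j\Big(\frac{u-a_j}{u+i}\Big)^M
\]
is bounded on $\C_+$. The product is outer, so $1/O\in N^+$. Thus $O$ is outer.

\medskip\noindent{\bf Condition (B).} By the Plemelj--Privalov theorem, $L(0,\cdot)$ is uniformly continuous on $\overline{\C_+}$. Since $L-e_3\in H^p$, it follows that $L\to e_3$ as $|u|\to\infty$. So $\Lambda$ is continuous on $\overline{\C_+}\cup\{\infty\}$, and by \eqref{eq:Lfacts} it maps the boundary onto $\Gamma$. If $0\notin\Gamma$, then (A) holds with $M=0$. The argument principle identifies $n$ with the winding number. By compactness, $\inf|\Lambda|>0$ exactly when $n=0$.

\medskip\noindent{\bf Condition (C).} As in (B), $\Lambda$ is continuous on $\overline{\C_+}\cup\{\infty\}$ and equals $1$ at $\infty$. Deforming the contour in \eqref{eq:L} continues $\Lambda$ holomorphically across each real point. Its zeros in $\overline{\C_+}$ are therefore finite in number and of finite order, and (A) holds. \qed

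\section{Applications}\label{sec:appl}

\subsection{The question: what is left of the order parameter?}\label{sec:phases}

By Theorem \ref{th:scat}, the answer is found by solving \eqref{eq:nspin}. For $n\leqslant2$ the solutions are known \cite{BLS,YDGF}, and we include the short computation.

\medskip\noindent{\bf Proof of Corollary \ref{cor:phases}:} If $n=0$, then $\Delta_P=0$. If $n=1$, then $P=(u-x_1)e_3-D$ with $|D|=y_1$, and \eqref{eq:nspin} reads $\dot D=2x_1e_3\times D$. This gives (II).

Let $n=2$. Translating $u$ and passing to a frame that rotates about $e_3$ preserves both \eqref{eq:nspin} and $|D|$, so we may assume $x_1+x_2=0$. Then $Q=u^4+q_2u^2+q_1u+q_0$ and $P=(u^2+b)e_3-uD+F$, with $D$ and $F$ planar. With $\rho=|D|^2$ we find
\[
q_2=2b+\rho,\qquad q_1=-2D\cdot F,\qquad q_0=b^2+|F|^2,\qquad \dot D=-2e_3\times F,\qquad\dot F=2b\,e_3\times D .
\]
It follows that
\[
\dot\rho^2=\mathcal C(\rho):=16\rho\Big(q_0-\frac{(q_2-\rho)^2}{4}\Big)-4q_1^2,\qquad\ddot\rho=8(|F|^2+b\rho)=\tfrac12\,\mathcal C'(\rho).
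\]
Here $q_2=y_1^2+y_2^2-2x_1^2$, $q_1=2x_1(y_1^2-y_2^2)$ and $q_0=(x_1^2+y_1^2)(x_1^2+y_2^2)$. Substituting shows that $\mathcal C$ is the right side of \eqref{eq:cubic}. Its roots are simple, since $u_1\ne u_2$.

The conditions $\rho\geqslant0$ and $\mathcal C(\rho)\geqslant0$ confine $\rho$ to $[(y_1-y_2)^2,(y_1+y_2)^2]$, except possibly for the value $\rho=0$ when $x_1=x_2$. That value cannot occur, since it would give $8|F|^2=\frac12\mathcal C'(0)<0$. So $\rho$ oscillates periodically between the two simple roots at the ends of the interval. \qed

\subsection{The interaction quench}\label{sec:quench}

The standard experiment prepares the ground state for a coupling $g_0$ and then switches the coupling to $g$. For a constant density of states $\nu$ on the band $[-W,W]$ and an initial gap $\Delta_0>0$, the datum is
\begin{equation}\label{eq:quench}
S_0(\e)=\frac{\nu}{2}\,\frac{(\Delta_0,0,-\e)}{\sqrt{\e^2+\Delta_0^2}}\,\mathbf 1_{|\e|<W},\qquad
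\frac1{g_0}=\nu s_0,\qquad s_0:=\operatorname{arsinh}\frac W{\Delta_0}.
\end{equation}

\begin{theorem}[Phase diagram of the quench]\label{th:quench}
Let $S_0$ be given by \eqref{eq:quench}, let $g>0$ and put $\beta=1/g_0-1/g$. For $\beta>\pm\pi\nu/2$ the equation
\begin{equation}\label{eq:ypm}
\frac\nu2\int_{-W}^W\frac{y\,(y\pm\Delta_0)}{(\e^2+y^2)\sqrt{\e^2+\Delta_0^2}}\,d\e=\beta
\end{equation}
has a unique solution $y_\pm>0$. The order parameter is real, and as $t\to+\infty$:
\begin{enumerate}
\item[(I).] If $\beta\leqslant-\pi\nu/2$, then $\Delta(t)\to0$.
\item[(II).] If $-\pi\nu/2<\beta\leqslant\pi\nu/2$, then $\Delta(t)$ converges to a limit of modulus $y_-$.
\item[(III).] If $\beta>\pi\nu/2$, then $\Delta(t)^2$ is asymptotic to a periodic function with minimum $(y_--y_+)^2$ and maximum $(y_-+y_+)^2$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof:} The equation and the datum are invariant under $\e\mapsto-\e$ combined with the rotation by $\pi$ about $e_1$. By uniqueness, $D_2=0$ and $\Delta$ is real. Put
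\[
H(u)=\frac\nu2\int_{-W}^W\frac{d\e}{(\e-u)\sqrt{\e^2+\Delta_0^2}},\qquad f_\pm(u)=-(u\pm i\Delta_0)H(u).
\]
Then $L(0,u)=g\,(\Delta_0H,\,0,\,-\beta-uH)$, and so
\[
\Lambda=g^2(f_+-\beta)(f_--\beta).
\]
We count the solutions of $f_\pm=\beta$ in $\C_+$, keeping in mind that $\beta<\nu s_0$.

\medskip\noindent{\bf The boundary curves.} The functions $f_\pm$ are continuous maps from $\overline{\C_+}\cup\{\infty\}$ to the Riemann sphere, with $f_\pm(\infty)=\nu s_0$. At the band edges $H$ has logarithmic singularities, and $\real f_\pm\to+\infty$ there. For real $|\e|>W$ the number $H(\e)$ is real and nonzero, so $f_\pm(\e)\notin\R$. For $\e=\Delta_0\sinh s$ with $|s|<s_0$, direct integration gives
\[
H(\e+i0)=\frac{\nu\,(i\pi-k(s))}{2\Delta_0\cosh s},\qquad k(s)=\log\frac{\sinh(s_0+s)}{\sinh(s_0-s)},
\]
and therefore
\begin{equation}\label{eq:fpm}
f_\pm(\e+i0)=\frac{\nu}{2\cosh s}\Big[k(s)\sinh s\pm\pi+i\big(\pm k(s)-\pi\sinh s\big)\Big].
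\end{equation}
Since $k(s)$ has the sign of $s$, $f_-$ is real only at $s=0$. Suppose $f_+$ is real at some $s\neq0$. Then $k(s)=\pi\sinh s$ and $f_+=\frac{\pi\nu}2\cosh s$. If this value were below $\nu s_0$, we would have
\[
s_0-|s|>\frac\pi2\cosh s-|s|>1,\qquad\text{hence}\qquad|k(s)|\leqslant2|s|\coth1<\pi|\sinh s|,
\]
a contradiction. So the boundary values of $f_\pm$ can meet $(-\infty,\nu s_0)$ only at $\e=0$, where $f_\pm=\pm\pi\nu/2$.

\medskip\noindent{\bf Counting the zeros.} By the argument principle, the number of zeros of $f_\pm-\beta$ in $\C_+$ is locally constant for $\beta\ne\pm\pi\nu/2$. It vanishes for very negative $\beta$, because $\real f_\pm$ is bounded below. The function $f_\pm$ continues holomorphically across $0$, and \eqref{eq:fpm} gives
\[
f_\pm(u)=\pm\frac{\pi\nu}2-i\,\frac{\nu(\pi\mp2\coth s_0)}{2\Delta_0}\,u+O(u^2).
\]
Clearly $\pi+2\coth s_0>0$. The upper threshold can be reached only if $s_0>\pi/2$, and then $\pi-2\coth s_0>0$ too. So exactly one zero enters $\C_+$ through the origin as $\beta$ increases past $\pm\pi\nu/2$. Thus $f_\pm-\beta$ has no zero in $\C_+$ for $\beta\leqslant\pm\pi\nu/2$, and one simple zero for $\beta>\pm\pi\nu/2$.

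Since $f_\pm(-\overline u)=\overline{f_\pm(u)}$, this zero has the form $iy_\pm$. The equation $f_\pm(iy)=\beta$ is \eqref{eq:ypm}. We have $y_+\neq y_-$, because $f_+-f_-=-2i\Delta_0H$ does not vanish in $\C_+$.

Finally, on the boundary $\Lambda$ stays away from zero, apart from a simple zero at the origin when $|\beta|=\pi\nu/2$. So condition (A) of Theorem \ref{th:crit} holds, and Corollary \ref{cor:phases} applies. In case (II) the limit exists because $\Delta$ is real and continuous and $|\Delta|\to y_->0$. \qed

\medskip
Let $\Delta_s$ be the equilibrium gap for the new coupling, so that $1/g=\nu\operatorname{arsinh}(W/\Delta_s)$. For a wide band, $\beta/\nu$ approaches $\log(\Delta_s/\Delta_0)$. The thresholds then become $\Delta_0/\Delta_s=e^{\pm\pi/2}$, the values predicted in \cite{BL,YD}.

\subsection{Other problems}

The sign of $g$ can be absorbed in $S$, and $\int S_3\,d\e$ is conserved. After passing to a rotating frame, the results therefore also cover the equation
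\[
\partial_tS=\Big(\omega e_3+\mu\int_\R S\,d\omega'\Big)\times S
\]
for any constant $\mu\neq0$. This is the basic model of collective two-flavour oscillations in a homogeneous and isotropic neutrino gas, where solutions governed by a few collective modes are studied under the name of $N$-mode coherence \cite{Raffelt}.

\appendix

\section{Background results on analytic and harmonic functions}

A zero-free holomorphic function $f$ on $\C_+$ is \emph{outer} if $\log|f|$ is the Poisson integral of its boundary values. The class $N^+$ consists of the quotients of a bounded holomorphic function by a bounded outer function. For vectors and matrices, membership is understood entrywise.

\begin{theorem}[The Smirnov class, {\cite[Chapter II]{Garnett}}]\label{th:smirnov}
\begin{enumerate}
\item[(i)] $N^+$ is an algebra containing $H^p$, $H^\infty$ and all outer functions. It contains every holomorphic function dominated by the modulus of an outer function. If $f\in N^+$, $\cB$ is a finite Blaschke product and $f/\cB$ is holomorphic, then $f/\cB\in N^+$.
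\item[(ii)] A nonzero $f\in N^+$ has nonzero boundary values a.e., and $\log|f|$ is at most the Poisson integral of $\log|f(\cdot+i0)|$. The same inequality holds for the norms of vector and matrix functions. In particular, bounded boundary values imply $f\in H^\infty$.
\item[(iii)] $f$ is outer if and only if both $f$ and $1/f$ belong to $N^+$. If $m\geqslant 0$ and $\int|\log m|(1+\e^2)^{-1}d\e<\infty$, there is an outer function with modulus $m$ on $\R$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Two facts from potential theory]\label{th:potential}
\begin{enumerate}
\item[(i)] {\rm\cite[Section 3.6]{Ransford}} Let $Z\subset\C_+$ be finite, and let $v$ be subharmonic and bounded above on $\C_+\setminus Z$. If $\limsup v\leqslant0$ at every real point, then $v\leqslant0$.
\item[(ii)] {\rm\cite[Chapter II]{FK}} Let $z$ be a local coordinate vanishing at a point of a compact Riemann surface. There is a real function, harmonic away from that point, which differs from $\imag(1/z)$ by a function harmonic near the point.
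\end{enumerate}
\end{theorem}

\begin{lemma}[Boundary values]\label{lm:bv}
Let $f_k$ be holomorphic and uniformly bounded on a rectangle $(a,b)\times(0,\delta)$, and suppose $f_k\to f$ pointwise. Then $f_k(\cdot+i0)\to f(\cdot+i0)$ weak-$*$ in $L^\infty(a,b)$. A bounded holomorphic function on the rectangle whose boundary values on $(a,b)$ are real a.e.\ extends holomorphically by reflection.
\end{lemma}

\noindent{\bf Proof:} Boundary values exist a.e.\ by Fatou's theorem. For $\chi\in C_c^\infty\big((a,b)\times(-\delta,\delta)\big)$, Green's formula and bounded convergence give
\[
\int f_k(x+i0)\chi(x,0)\,dx=2i\iint_{y>0}f_k\,\overline\partial\chi\,dx\,dy .
\]
The first claim follows by dominated convergence. For the second, add the corresponding identity for the reflected function on the lower rectangle. The boundary terms cancel, so the extension is annihilated by $\overline\partial$ in the sense of distributions. \qed

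\end{document}
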